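\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf R}
\newcommand{\cP}{\mathcal P}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\pf}{\noindent{\bf Proof.}\ }
\newcommand{\ef}{\hfill$\blacksquare$\vskip 3mm}
\newcommand{\step}[2]{\medskip\noindent{\bf Step #1.}\ #2\smallskip}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Remark}[Theorem]{Remark}

\begin{document}
\title{Finite time drying for the two-dimensional\\ viscous shallow water equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that solutions of the viscous shallow water equations in the plane, with positive initial height and no external force, can dry in finite time. For Marche's Saint-Venant system this happens for classical solutions. The initial height can be arbitrarily close to a constant, and the data can be arbitrarily small in the critical Besov spaces with any summation index larger than one. We also determine the exact H\"older regularity of the height that separates drying from global existence for radial flows.
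\end{abstract}

\section{Introduction}

We study the viscous shallow water equations in $\R^+\times\R^2$:
\begin{equation}\label{SW}
\left\{\begin{array}{l}
\p_t\rho+\dv(\rho u)=0,\\
\p_t(\rho u)+\dv(\rho u\otimes u)-\dv(2\mu\rho D(u))-\na(\lambda\rho\dv u)+g\rho\na\rho=0,\\
(\rho,u)|_{t=0}=(\rho_0,u_0).
\end{array}\right.
\end{equation}
The unknowns are the height $\rho$ and the velocity $u$, and $D(u)$ is the symmetric part of $\na u$. The numbers $\mu>0$, $\lambda\ge0$ and $g>0$ are constants. Two cases are of particular interest. For $\lambda=0$ the system has the Bresch--Desjardins entropy \cite{BD}. For $\lambda=2\mu$ it is Marche's Saint-Venant system, which is derived from the free surface Navier-Stokes equations \cite{Mar,BN}.

Chen, Miao and Zhang \cite{CMZ} proved local well-posedness for the compressible Navier-Stokes equations with density dependent viscosities, of which \eqref{SW} is their main example. In the plane their assumption reads
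\begin{equation}\label{crit}
(\rho_0-1,u_0)\in\dot B^{\frac2p}_{p,1}\times\dot B^{\frac2p-1}_{p,1},\qquad \inf\rho_0>0,
\end{equation}
with $1<p\le2$. Danchin \cite{Dan14} extended the range to $p<4$. Small data in $(\dot B^0_{2,1}\cap\dot B^1_{2,1})\times\dot B^0_{2,1}$ give global solutions \cite{Dan00,CMZ08}. This theory leaves two questions. Are the local solutions global, or can the height reach zero? And is the summation index $1$ needed, or is smallness in the critical Sobolev space $\dot H^1\times L^2$ enough? For $\lambda=0$, this is essentially the norm controlled by the energy and the entropy.

The known results point towards global existence. No vacuum forms from smooth data in one dimension \cite{Has18,CDNP}. For $\lambda=0$, large radial solutions are global by work of Haspot \cite{Has19}, Huang, Meng and Zhang \cite{HMZ}, and Chen, Zhang and Zhu \cite{CZZ}; see \cite{HLM} for flows with swirl. K.~Li \cite{Li} proved global existence for radial $H^3$ data and all physically admissible $\lambda$. In three dimensions, implosion occurs for constant viscosities \cite{MRRS} and for viscosities $\rho^\delta$ with small $\delta$ \cite{CLZ}. Huang and B.~Li \cite{HL} showed that vacuum can form on the boundary of a ball for superlinear viscosities. We are not aware of an earlier example of breakdown for \eqref{SW} in the whole plane with positive initial height.

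The answer to both questions involves the exponent
\[
\kappa=1+\frac{\lambda}{2\mu+\lambda}\in[1,2).
\]
Thus $\kappa=1$ for $\lambda=0$, and $\kappa=\frac32$ for Marche's system. We write $C^k$ for $C^{0,k}$ if $k\le1$, and for $C^{1,k-1}$ if $1<k<2$. A vector field is called radial if it is a radial function times $x$.

\begin{Definition}
Radial data $(\rho_0,u_0)$ are admissible if $u_0\in C_c^\infty$, $\rho_0>0$, $\rho_0-1$ is compactly supported and belongs to $W^{1,p_0}$ for some $p_0>4$, and $\na\rho_0$ is locally H\"older continuous away from the origin.
\end{Definition}

Admissible data generate a unique maximal strong solution, whose lifespan we denote by $T^*$ (Proposition \ref{local}). Our first result is the following.

\begin{Theorem}\label{dry}
Let $\frac12<k<\kappa$, $q>1$ and $\varepsilon>0$, and set $s=\frac{2k}{\kappa-k}$. There exist admissible data with $\rho_0-1\in C^k\cap\dot B^2_{1,1}$ such that $T^*\le\varepsilon$, $\rho(t,0)\to0$ as $t\to T^*$, and
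\begin{equation}\label{profile}
C^{-1}\le\frac{\rho(t,x)}{\min\{1,\ \rho(t,0)+|x|^s\}}\le C\quad\text{on }[0,T^*)\times\R^2 .
\end{equation}
The data can be chosen to satisfy either of the following conditions.

\smallskip
(a) {\bf Almost flat surface:} $\|\rho_0-1\|_{L^1\cap L^\infty\cap\dot B^2_{1,1}}+\|u_0\|_{\dot B^1_{1,q}}\le\varepsilon$.

\smallskip
(b) {\bf Prescribed velocity:} $\|\rho_0-1\|_{L^1\cap\dot B^2_{1,q}}\le\varepsilon$, and $u_0$ is any given radial field in $C_c^\infty$ with $\dv u_0(0)>0$.
\end{Theorem}

The restriction $k<\kappa$ cannot be removed for radial flows.

\begin{Theorem}\label{global}
If the data are admissible and $|\na\rho_0(x)|\le C|x|^{\kappa-1}$, then $T^*=\infty$. In particular, this holds for all admissible data with $\rho_0\in C^\kappa$.
\end{Theorem}

\begin{Remark}
The data of Theorem \ref{dry} satisfy \eqref{crit} for every $p$, and the solution is the one constructed in \cite{CMZ,Dan14}; see Remark \ref{same}. So the local theorems of these papers cannot be made global. Moreover, $\dot B^2_{1,q}\times\dot B^1_{1,q}$ is embedded in $\dot B^{2/p}_{p,q}\times\dot B^{2/p-1}_{p,q}$ for all $p\ge1$. Hence global existence for small data fails as soon as either of the two summation indices exceeds $1$. In particular, it fails in $(H^1\cap L^\infty)\times L^2$.
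\end{Remark}

\begin{Remark}
If $\lambda>0$, we may take $k>1$, and then the solution is classical on $[0,T^*)\times\R^2$. For Marche's system, drying occurs from heights in $C^{1,\gamma}$ for every $\gamma<\frac12$, and never from admissible heights in $C^{1,\frac12}$. For $\lambda=0$, it occurs from heights in $W^{1,p}$ for every finite $p$, and never from admissible Lipschitz heights. Since $\na u=D(u)$ for radial fields, the case $\lambda=0$ also covers the model with viscous term $\dv(\rho\na u)$.
\end{Remark}

\begin{Remark}
We do not settle whether $C^\infty$ data without symmetry can produce a singularity. The situation resembles that of the axisymmetric Euler equations without swirl, for which smooth solutions are global while $C^{1,\gamma}$ solutions can blow up \cite{Elg}.
\end{Remark}

Let us describe the mechanism. Put $\theta=\frac{\kappa-k}2$. Where viscosity dominates inertia, a weighted form of $\p_r\log\rho$ is almost constant along particle paths. As a result, a cusp $|x|^k$ in the initial height keeps the property $\p_r\rho^\theta\ge cr^{k-1}$, however much it is stretched. This gives $\rho\ge cr^s$, so a given mass near the origin cannot be spread over an arbitrarily large disc. If the surrounding fluid continues to pull, the solution must break down. The main difficulty is to show that inertia remains negligible up to the singular time, although $\na u$ becomes unbounded. We do this with barriers for $u/r$ that are built from the mean height of the solution itself.

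The effective velocity that we use goes back to \cite{BD}. Its weighted evolution law \eqref{eqV} for $\lambda\neq0$ appears in \cite{Li}. The weighted momentum identity and the first comparison in Section 5 are also close to arguments in that paper. For data of higher regularity, Theorem \ref{global} is contained in the works cited above; what it adds is the endpoint regularity.

The paper is arranged as follows. Section 2 contains the radial equations and the local theory. Section 3 gives the estimates near the origin. Theorem \ref{dry} is proved in Section 4, and Theorem \ref{global} in Section 5.

\section{The radial equations and the local theory}

After a dilation of $x$ we may assume that $2\mu+\lambda=1$. We set $n=\lambda\in[0,1)$, so that $\kappa=1+n$. If $(\rho,u)$ is a solution and $A,l>0$, then
\begin{equation}\label{scale}
\bigl(A\rho(l^2t,lx),\ lu(l^2t,lx)\bigr)\ \text{ is a solution with $g$ replaced by }gl^2/A.
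\end{equation}
For this reason we allow any constant $\bar\rho>0$ as the height at infinity in Sections 2 and 3.

Let $r=|x|$. We use the letter $u$ also for the radial component of the velocity, and we put
\[
D_t=\p_t+u\p_r,\qquad a=\frac ur,\qquad w=\frac{\rho_r}\rho,\qquad v=u+w.
\]
The system becomes
\begin{equation}\label{rad}
D_t\log\rho=-(u_r+a),\qquad D_tu=(u_r+a)_r+w(u_r+na-g\rho).
\end{equation}
Dividing the second equation by $r$, we get
\begin{equation}\label{eqa}
\cP a=-g\rho\frac wr,\qquad\text{where}\quad
\cP f=D_tf+af-f_{rr}-\Bigl(\frac3r+w\Bigr)f_r-\kappa\frac wrf .
\end{equation}
We regard $\cP$ as a linear operator whose coefficients are given by the solution. For $f>0$ and $\chi=-rf_r/f$, one has
\begin{equation}\label{Pf}
r^2\frac{\cP f}f=r^2(D_t\log f+a)+r\chi_r+\chi(2-\chi)+rw(\chi-\kappa).
\end{equation}
The first equation in \eqref{rad} gives $D_tw=-(u_r+a)_r-u_rw$. Therefore
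\begin{equation}\label{eqv}
D_tv=(na-g\rho)w=(na-g\rho)(v-u).
\end{equation}

We label the particles by their mass radius $y$, and denote by $M$ the mean height in the disc of radius $r$:
\[
y^2=2\int_0^r\rho\,r'dr',\qquad M=\frac{y^2}{r^2}.
\]
Then $D_ty=0$, $y\,dy=\rho r\,dr$, $D_tM=-2aM$ and $M(t,0)=\rho(t,0)$. By \eqref{eqv}, the function $V=M^{n/2}v$ satisfies
\begin{equation}\label{eqV}
D_tV=-nM^{n/2}au-g\rho\,(V-M^{n/2}u).
\end{equation}
Finally, the energy identity gives
\begin{equation}\label{energy}
\int_0^\infty\bigl(\rho u^2+g(\rho-\bar\rho)^2\bigr)r\,dr+2(1-n)\int_0^tD(t')\,dt'\le E_0,
\qquad D=\int_0^\infty\rho(u_r^2+a^2)r\,dr,
\end{equation}
where $E_0$ is the initial value of the first integral.

\begin{Proposition}\label{local}
For admissible data, \eqref{SW} has a unique maximal radial solution such that $\rho>0$ and
\[
\rho-\bar\rho\in C([0,T];W^{1,p}),\qquad u,\ \p_tu,\ \na^2u\in L^p((0,T)\times\R^2)
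\]
for all $T<T^*$ and $\frac43\le p\le p_0$. It has the following properties.

(a) The functions $u$, $\na u$ and $a$ are H\"older continuous on $[0,T]\times\R^2$ and vanish at infinity. The solution is classical for $x\ne0$, and everywhere if $\na\rho_0$ is H\"older continuous.

(b) If $\rho$, $\rho^{-1}$, $u$ and $a$ are bounded on $[0,T^*)\times\R^2$, then $T^*=\infty$.
\end{Proposition}

\pf For radial fields, the momentum equation is equivalent to
\begin{equation}\label{heat}
\p_tu-\Delta u=-u\cdot\na u+\bigl(2\mu D(u)+(\lambda\dv u-g\rho)I\bigr)\na\log\rho .
\end{equation}
Let $X$ be the flow and $\tilde u=u\circ X$. Then $X=x+\int_0^t\tilde u\,dt'$ and $\rho\circ X=\rho_0/\det\na X$, and \eqref{heat} takes the form
\[
\p_t\tilde u-\Delta\tilde u=F_1(\na X)\na^2\tilde u+F_2(\rho_0,\na X,\na\tilde u)(\na\rho_0,\na^2X).
\]
Here $F_1,F_2$ are smooth, $F_1(I)=0$, and the last term is linear in $(\na\rho_0,\na^2X)$. We work in a ball of the parabolic Sobolev space $W^{2,1}_{4/3}\cap W^{2,1}_{p_0}$, among functions with initial value $u_0$. Since $p_0>4$, $\na\tilde u$ is bounded there, and $\|\na X-I\|_\infty+\sup_t\|\na^2X\|_p\le CT^{1/4}$. So for small $T$ the right-hand side is small in $L^p((0,T)\times\R^2)$, with a small Lipschitz constant. Maximal regularity for the heat equation \cite[Ch.~IV]{LSU} and the contraction principle give a unique local solution. Its existence time depends only on $\inf\rho_0$, on the $W^{1,p}$ norms of $\rho_0-\bar\rho$, and on the trace norms of $u_0$. By uniqueness it is radial.

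The first assertion of (a) follows from the parabolic Sobolev embedding and the formula $a=\int_0^1\dv u(t,\tau x)\,\tau\,d\tau$. Since $\p_t(\na\rho\circ X)\in L^{p_0}$, the identity \eqref{eqv} holds along almost every path. Solving this linear equation for $v$, we see that $\na\rho$ is locally H\"older continuous along the paths that start where $\na\rho_0$ is. The local Schauder estimates for \eqref{heat} complete the proof of (a).

For (b), suppose that $T^*<\infty$. The Jacobian of $X$ is bounded above and below. Hence \eqref{eqv} shows that $\na\log\rho$ is bounded in $L^{p_0}+L^\infty$, and that $\|\na\rho(t)\|_p\le C(1+\sup_{t'\le t}\|u(t')\|_p)$. The $L^{p_0}$ norm of the right-hand side of \eqref{heat} is thus at most
\[
C\bigl(1+\|\na u\|_\infty+\|\na u\|_{p_0}+\sup_{t'\le t}\|u(t')\|_{p_0}\bigr).
\]
By interpolation, maximal regularity and Gronwall's lemma, $u\in W^{2,1}_{p_0}$ up to $T^*$. Then $\na u$ is bounded, and the same argument applies with $p=\frac43$. The continuity equation bounds $\rho-\bar\rho$ in $L^p$. So the solution can be continued beyond $T^*$, which is a contradiction. \ef

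\begin{Remark}\label{same}
The solution above belongs, for $p=3$, to the space
\[
E^p_T=C([0,T];\dot B^{\frac2p}_{p,1})\times\bigl(C([0,T];\dot B^{\frac2p-1}_{p,1})\cap L^1(0,T;\dot B^{\frac2p+1}_{p,1})\bigr),
\]
because $L^{4/3}\cap L^3\subset\dot B^{-1/3}_{3,1}$. By \cite{Dan14}, solutions in $E^p_T$ with height bounded away from zero are unique for $1<p<4$, without any symmetry assumption. These spaces increase with $p$. Hence our solution coincides with those of \cite{CMZ,Dan14}.
\end{Remark}

We will use the classical comparison principle for $\cP$ in regions $\{0<t\le T,\ y_1<y<y_2\}$: if $\cP z\ge0$, and $z\ge0$ on the parabolic boundary, then $z\ge0$. For $y_2=\infty$ we require that $a$ and $w/r$ be bounded, and that $\liminf_{y\to\infty}z\ge0$ uniformly in $t$. For $y_1=0$ it is enough that $z$ be bounded below near the axis, provided that
\begin{equation}\label{axis}
\cP(e^{\Lambda t}r^{-j})\ge0\quad\text{for some }j>0,\ \Lambda\ge0.
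\end{equation}
Indeed, one adds a small multiple of this function to $z$ and lets the multiple tend to zero.

Away from the origin, the velocity is controlled by the energy.

\begin{Lemma}\label{ext}
Let $y_1>0$, and assume that $\Lambda^{-1}\le\rho,M\le\Lambda$ for $t\le T$ and $y\ge y_1$. Then
\[
|u|\le C\bigl(E_0^{1/2}+\|u_0\|_\infty+g\bigr)\quad\text{for }t\le T,\ y\ge2y_1,
\]
with $C=C(\Lambda,y_1)$. In the same region, $u$ satisfies a H\"older estimate in $(t,y)$ that depends only on $\Lambda$, $y_1$, and upper bounds for $E_0$, $g$ and $\|u_0\|_{C^1}$.
\end{Lemma}

\pf Let $\Sigma_1=\rho(u_r+na)-\frac g2\rho^2$ and $\Sigma_2=\rho(nu_r+a)-\frac g2\rho^2$. The momentum equation is $\rho rD_tu=(r\Sigma_1)_r-\Sigma_2$. Since $\p_r=\rho M^{-1/2}\p_y$, in the variables $(t,y)$ it reads
\[
\p_tu=\p_y\bigl(\rho^2M^{-1}u_y+b_1u+f_1\bigr)+b_2u_y+b_3u+f_2,
\]
where $|b_i|\le C$ and $|f_i|\le Cg$ for $y\ge y_1$. Moreover $\int u^2y\,dy\le E_0$. We conclude by the De Giorgi--Nash local $L^\infty$ and H\"older estimates \cite[Ch.~III, Theorems 8.1 and 10.1]{LSU}, applied in cylinders of fixed size. \ef

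\section{Estimates near the origin}

Fix $k\in(\frac12,\kappa)$, and let $\theta=\frac{\kappa-k}2\in(0,1)$ and $s=k/\theta$. We define
\[
W=r^{1-k}M^\theta w,\qquad U=r^{1-k}M^\theta u .
\]
Since $r^{1-k}M^\theta=y^{1-k}M^{n/2}$, we have $U+W=y^{1-k}V$. So \eqref{eqV} becomes
\begin{equation}\label{eqW}
D_t(U+W)=-naU-g\rho W .
\end{equation}
We also put
\[
Y=r^kM^{-\theta},\qquad \zeta=rw=WY,\qquad \xi=\frac{rM_r}M=2\Bigl(\frac\rho M-1\Bigr).
\]
Note that $r\xi_r=(2+\xi)(\zeta-\xi)$ and $r^2a=UY$. In this section, $c$ and $C$ depend only on $n$, $k$ and a given number $L\ge2$.

\begin{Lemma}\label{shape}
Assume that $L^{-1}\le W\le L$ for $0<y\le1$ at some time. Then at that time, for $0<y\le1$,
\[
Y\le C,\qquad M\le\rho\le CM,\qquad 0\le\xi\le CY,\qquad cr^{k-1}\le\p_r\rho^\theta\le Cr^{k-1}.
\]
\end{Lemma}

\pf Since $w>0$, the height is increasing and $M\le\rho$. The identity
\[
\p_r\rho^\theta=\theta Wr^{k-1}(\rho/M)^\theta
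\]
gives the lower bound for $\p_r\rho^\theta$. Hence $\rho\ge cr^s$ and $M\ge cr^s$, that is, $Y\le C$. Then $\zeta\le C$, so $\rho(r')\ge(r'/r)^C\rho(r)$ for $r'<r$. This yields $\rho\le CM$, and with it the upper bound for $\p_r\rho^\theta$. Finally,
\[
\xi\le2\,\frac{\rho-\rho(t,0)}M\le C\,\frac{\rho^{1-\theta}(\rho^\theta-\rho(t,0)^\theta)}M\le CY .
\]
\ef

\begin{Lemma}\label{barrier}
There exist $\omega,\varepsilon_1>0$ and $\sigma\in(0,2/s]$, depending only on $n,k,L$, with the following property. Let $B=(r^k+\omega M^\theta)^{-\kappa/k}$. If $L^{-1}\le W\le L$ and $|U|\le\varepsilon_1$ for $0<y\le1$, then in this region
\[
\cP B\ge0,\qquad \cP r^{-\kappa}\ge0,\qquad \cP M^{-\sigma}\le0,\qquad \cP1\le-\frac w{2r},
\]
and $cM^{-\kappa/s}\le B\le CM^{-\kappa/s}$.
\end{Lemma}

\pf We use \eqref{Pf} and Lemma \ref{shape}. Let $G=Y/(Y+\omega)$, with $\omega\le1$. For $f=B$ we have
\[
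\chi=\kappa\bigl(G+(1-G)\xi/s\bigr),\qquad
r\chi_r=\kappa kG(1-G)(1-\xi/s)^2+\frac\kappa s(1-G)(2+\xi)(\zeta-\xi).
\]
The key point is that $(1-G)Y=\omega G$, so that $(1-G)(\xi+\zeta)\le C\omega G$, with $C$ independent of $\omega$. It follows that
\[
\kappa G\le\chi\le(\kappa+C\omega)G,\qquad r\chi_r\ge-C\omega G,\qquad
\zeta(\chi-\kappa)\ge-\kappa\zeta(1-G)\ge-C\omega G .
\]
Moreover $D_t\log B=-\frac\kappa k\bigl(kG-2\theta(1-G)\bigr)a$ and $r^2|a|=|U|Y\le C\varepsilon_1G$. Therefore
\[
r^2\frac{\cP B}B\ge G\bigl(\kappa(2-\kappa)-C\omega-C\varepsilon_1\bigr).
\]
Since $\kappa<2$, this is positive for small $\omega$ and $\varepsilon_1$. We now fix $\omega$. The bounds for $B$ follow from $r^k\le CM^\theta$.

For $f=r^{-\kappa}$, the right-hand side of \eqref{Pf} is $\kappa(2-\kappa)-nUY$, which is positive for small $\varepsilon_1$. For $f=M^{-\sigma}$ with $0\le\sigma\le1$, we have $\chi=\sigma\xi$, and the right-hand side is
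\[
(1+2\sigma)UY+\sigma(2+\xi)(\zeta-\xi)+\sigma\xi(2-\sigma\xi)+\zeta(\sigma\xi-\kappa)\le\zeta(C\varepsilon_1+C\sigma-\kappa).
\]
This is at most $-\zeta/2$ if $\sigma$ and $\varepsilon_1$ are small. The case $\sigma=0$ gives the bound for $\cP1$. \ef

The next proposition is the heart of the proof. It says that the structure of the cusp persists for as long as the strain $a$ on one material circle is small and positive. No lower bound for $\rho(t,0)$ is involved.

\begin{Proposition}\label{core}
There exist $\varepsilon_0,c_0\in(0,\frac12]$, depending only on $n,k,L$, such that the following holds. Let $T<T^*$, and let
\[
0<m_1\le m_2\le\varepsilon_0,\qquad g\le\varepsilon_0m_1,\qquad gT\le\varepsilon_0.
\]
Assume that $2/L\le W\le L/2$ and $\rho\le L$ for $t=0$, $0<y\le1$, and that
\[
m_1\le a\le m_2\quad\text{on }\{t=0,\ y\le1\}\cup\{t\le T,\ y=1\}.
\]
Then, for $t\le T$ and $0<y\le1$,
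\begin{gather}
L^{-1}\le W\le L,\qquad M\le L,\qquad r\le C,\qquad c\le\frac{\rho}{\rho(t,0)+r^s}\le C,\label{c1}\\
\frac{m_1}2\Bigl(1+\frac{ct}{1+t}M^{-\sigma}\Bigr)\le a\le Cm_2M^{-\kappa/s}.\label{c2}
\end{gather}
Moreover, $\rho\ge c_0$ at $y=1$. For $\frac12\le y\le1$, the functions $\rho^{\pm1}$, $M^{\pm1}$, $u$ and $w$ are bounded by $C$.
\end{Proposition}

\pf We assume that on some interval $[0,T']\subset[0,T]$,
\[
\text{(H1)}\quad L^{-1}\le W\le L,\qquad\qquad\text{(H2)}\quad a\ge0,\quad U\le\varepsilon_1,
\]
for $0<y\le1$, and we show that these inequalities are then strict, uniformly in $y$. They hold strictly at $t=0$ if $\varepsilon_0$ is small. The functions $a$ and $U$ are continuous up to the axis, and by \eqref{eqW}, $W$ is continuous in $t$ uniformly in $y\in(0,1]$. So it will follow that (H1) and (H2) hold on $[0,T]$.

Initially $M\le\rho\le L$, and $M$ decreases along paths by (H2). Hence $M\le L$, and Lemma \ref{shape} gives the rest of \eqref{c1}. Since $y^2=Mr^2$, it also gives $M\ge c$ for $\frac12\le y\le1$. By Lemma \ref{barrier}, the condition \eqref{axis} holds with $j=\kappa$.

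We have $B\ge c$, $\cP B\ge0$ and $\cP a\le0$. The comparison principle gives $a\le Cm_2B$, which is the upper bound in \eqref{c2}. Since $r\le CM^{1/s}$ and $k<2$, we deduce that
\begin{equation}\label{Usmall}
U=ar^{2-k}M^\theta\le Cm_2M^\beta,\qquad \beta=\frac{2-\kappa}s>0 .
\end{equation}

For the lower bound, let $f=1+c_1\frac t{1+t}M^{-\sigma}$. Observe that
\[
\frac wr=Wr^{k-2}M^{-\theta}\ge cM^{-2/s}\ge cM^{-\sigma}.
\]
So for small $c_1$, Lemma \ref{barrier} gives
\[
\cP f\le-\frac w{2r}+c_1M^{-\sigma}\le-\frac w{4r},
\]
and $f\le2$ on the parabolic boundary. Since $g\rho\le C\varepsilon_0m_1$, we get
\[
\cP\Bigl(a-\frac{m_1}2f\Bigr)\ge\Bigl(\frac{m_1}8-g\rho\Bigr)\frac wr\ge0
\]
for small $\varepsilon_0$. This proves the lower bound in \eqref{c2}. Together with \eqref{Usmall}, it shows that (H2) is strict.

It remains to integrate \eqref{eqW} along a path. Since $a\ge0$ and $D_tM^\beta=-2\beta aM^\beta$, the bound \eqref{Usmall} gives
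\[
\int_0^taU\,dt'\le Cm_2\int_0^taM^\beta dt'\le Cm_2L^\beta ,
\]
however large $\int_0^ta\,dt'$ may be. Hence $|W(t,y)-W(0,y)|\le C(m_2+gT)\le C\varepsilon_0$, and (H1) is strict for small $\varepsilon_0$. The last assertions follow from \eqref{c1}, \eqref{c2} and the lower bound for $M$. \ef

\begin{Remark}\label{end}
Suppose that $T^*<\infty$, that Proposition \ref{core} applies for every $T<T^*$, and that $\rho^{\pm1}$ and $u$ are bounded for $t<T^*$, $y\ge1$. Then \eqref{profile} holds, and $\rho(t,0)$ is decreasing. If its limit were positive, then $\rho^{\pm1}$, $u$ and $a$ would be bounded by \eqref{c1} and \eqref{c2}, contrary to Proposition \ref{local}(b). So $\rho(t,0)\to0$.
\end{Remark}

\section{The proof of drying}

Let $\psi$ be a smooth nonincreasing function that equals $1$ on $[0,\frac12]$ and $0$ on $[1,\infty)$. To estimate the data we use the following standard fact. If $(\phi_j)$ is a bounded sequence in $C_c^\infty(\R^2)$ and $m\in\{1,2\}$, then
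\begin{equation}\label{atoms}
\Bigl\|\sum_jc_j2^{j(2-m)}\phi_j(2^jx)\Bigr\|_{\dot B^m_{1,q}}\le C\|(c_j)\|_{\ell^q}.
\end{equation}
In particular, a compactly supported function $f$ with $|\na^if|\le C_i|x|^{k-i}$ for all $i\ge1$ belongs to $\dot B^2_{1,1}$. Since $k>\frac12$, it also belongs to $W^{1,p_0}$ for some $p_0>4$.

\subsection{Proof of Theorem \ref{dry}(a)}

We construct a drying solution for all sufficiently small $g$, and rescale it at the end.

\step1{The data}

Let $\Phi\in C^\infty(0,\infty)$ be nonincreasing, with $\Phi=1-(r/4)^k$ for $r\le2$ and $\Phi=0$ for $r\ge4$. Fix a small $\eta\in(0,\frac12]$ and set $\rho_0=1-\eta\Phi$. Then $y\le r\le\sqrt2\,y$ at $t=0$. There is $L=L(\eta)$ for which $\rho_0$ satisfies the assumptions of Proposition \ref{core}. Let $\varepsilon_0,c_0$ be the corresponding constants, and put $\tau=(c_0/2)^{\kappa/2}\le\frac12$. For small $\alpha>0$ we take
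\[
u_0=\frac{\alpha r}{1+r^2}\,\psi(r/R),\qquad\text{with $R$ determined by}\quad
\int_0^\infty u_0\,dr=\frac2\kappa(1-\tau).
\]
Then $c\le\alpha\log R\le C$ and $\|u_0\|_2^2\le C\alpha$. By \eqref{atoms},
\begin{equation}\label{norms}
\|\rho_0-1\|_{L^1\cap L^\infty\cap\dot B^2_{1,1}}\le C\eta,\qquad
\|u_0\|_{\dot B^1_{1,q}}\le C\alpha(\log R)^{1/q}\le C\alpha^{1-1/q}.
\end{equation}
The constants in \eqref{norms} are independent of $\eta$ and $\alpha$.

The parameters are chosen in the order $\eta$, $\alpha$, $m_1$, $g$. From now on, $c$ and $C$ may depend on $\eta$ but not on the other three, and $o(1)$ refers to $\alpha\to0$ for fixed $\eta$. We always require $m_1\le\alpha/6$, $g\le\varepsilon_0m_1$ and $gR^2\le\alpha\le\varepsilon_0/2$. In particular, $E_0\le C\alpha$.

Let $T<T^*$ and $T\le R^2$. We assume that on $[0,T]$,
\[
\text{(H3)}\quad m_1\le a\le\varepsilon_0\ \text{ at }y=1,\qquad\quad
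\text{(H4)}\quad c_0/4\le\rho\le2\ \text{ for }y\ge1 .
\]
Both hold strictly at $t=0$. We will show that they remain strict.

\step2{Consequences of the small energy}

Proposition \ref{core} applies with $m_2=\varepsilon_0$. Together with (H4), it shows that $\rho^{\pm1}$ and $M^{\pm1}$ are bounded for $y\ge\frac12$. Lemma \ref{ext} then gives $|u|\le C\sqrt\alpha$ for $y\ge1$. So the upper bound in (H3) is strict for small $\alpha$.

Let $\|\cdot\|$ denote the norm of $L^2((1,\infty),y\,dy)$. By \eqref{energy} and the inequality $u(r)^2\le\int_r^\infty(a^2+u_r^2)r'dr'$,
\begin{equation}\label{en}
\sup_{t\le T}\|u\|^2+\int_0^T\Bigl(\|a\|^2+\sup_{y\ge1}u^2\Bigr)dt\le C\alpha .
\end{equation}
Let $V_0=V|_{t=0}$. Solving \eqref{eqV}, we find for $y\ge1$ that
\[
|V-V_0|\le CZ+CgT|V_0|+Cg\int_0^T|u|\,dt,\qquad Z=\frac1y\int_0^Tu^2dt .
\]
By \eqref{en}, $yZ\le C\alpha$ and $\int_1^\infty Z\,dy\le C\alpha$, so that $\|Z\|\le C\alpha$. Using also $\log R\le C/\alpha$, we obtain
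\begin{equation}\label{VV}
\sup_{y\ge1}|V-V_0|+\|V-V_0\|\le C\alpha,\qquad \int_1^R|V-V_0|\,dy\le C\sqrt\alpha .
\end{equation}
In particular, $|w|\le C$ for $y\ge\frac12$.

\step3{Positivity of the strain}

For $y\ge\frac12$, the coefficients of $\cP$ are bounded, and $\cP a\ge-Cg$. We have $a\ge0$ at $t=0$, and also at $y=\frac12$ by \eqref{c2}. Thus, for a large $C_1$, the function $z=a+ge^{C_1t}$ satisfies $\cP z\ge0$, and hence $z\ge0$, for $y\ge\frac12$.

On $\frac12\le y\le2$, the operator $\cP$ is uniformly parabolic with bounded coefficients in the variables $(t,y)$. Let $\varphi=(y-\frac12)(2-y)$. Since $\varphi'\neq0$ at the zeros of $\varphi$, we have $\cP(e^{-C_2t}\varphi^2)\le0$ for a large $C_2$. Therefore $z\ge c\alpha e^{-C_2t}\varphi^2$, and at $y=1$,
\[
a\ge c_2\alpha e^{-C_2R^2}-ge^{C_1R^2},\qquad 0<c_2\le\tfrac12 .
\]
We choose $m_1=\frac13c_2\alpha e^{-C_2R^2}$, and then $g$ so small that $gR^2e^{C_1R^2}\le m_1$. The lower bound in (H3) is then strict. Moreover,
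\begin{equation}\label{pos}
a\ge-\alpha R^{-2},\qquad M\le1+C\alpha\qquad\text{for }y\ge1,
\end{equation}
where the second bound follows from the first and from $M|_{t=0}\le1$.

\step4{The height outside the cusp}

We have
\begin{equation}\label{rhoy}
\rho_y=M^{1/2}w=M^{\frac{1-n}2}(V-M^{n/2}u).
\end{equation}
By \eqref{en} and \eqref{VV}, $\rho_y=I_1+I_2$ for $y\ge1$, where $\|I_2\|\le C\sqrt\alpha$. The term $I_1$ comes from $w|_{t=0}$; it satisfies $0\le I_1\le C$ and vanishes for $y\ge4$. Since $\p_y(r^2)=2y/\rho$, an integration by parts gives
\[
\frac1M-\frac1\rho=\frac1{y^2}\Bigl[\Bigl(r^2-\frac1\rho\Bigr)\Big|_{y=1}+\int_1^y\frac{y'^2\rho_y}{\rho^2}\,dy'\Bigr].
\]
Hence, with $y_*=\alpha^{-1/4}<R$,
\begin{equation}\label{ratio}
|M/\rho-1|\le C\sqrt\alpha\quad\text{for }y\ge y_* .
\end{equation}
We now distinguish three regions.

If $y\ge R$, then by \eqref{en} the displacement of the particle is at most $C\sqrt{\alpha T}\le C\sqrt\alpha\,y$. So $M=1+o(1)$, and $\rho=1+o(1)$ by \eqref{ratio}.

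If $y_*\le y\le R$, we write \eqref{rhoy} as $\p_y\rho^{\kappa/2}=\frac\kappa2(M/\rho)^{\frac{1-n}2}(V-M^{n/2}u)$ and integrate from $y$ to $R$. By \eqref{VV} and \eqref{ratio},
\begin{equation}\label{key}
\rho(t,y)^{\kappa/2}=1-\frac\kappa2\int_y^RV_0\,dy'+\frac\kappa2\int_y^R\Bigl(\frac M\rho\Bigr)^{\frac{1-n}2}M^{n/2}u\,dy'+o(1).
\end{equation}
Here $V_0\ge0$. At $t=0$ we have $M=1+O(r^{-2})$ for $r\ge4$. Since $\alpha\log y_*=o(1)$, the choice of $R$ gives
\begin{equation}\label{total}
\frac\kappa2\int_{y_*}^RV_0\,dy=1-\tau+o(1).
\end{equation}
By \eqref{pos}, the last integral in \eqref{key} is at least $-C\alpha$. Thus $\rho\ge\tau^{2/\kappa}-o(1)=c_0/2-o(1)$. Also $\rho\le1+o(1)$, by \eqref{pos} and \eqref{ratio}.

If $1\le y\le y_*$, we use $I_1\ge0$ and $\int_1^{y_*}|I_2|\,dy\le C\sqrt{\alpha\log y_*}=o(1)$. Since $\rho\ge c_0$ at $y=1$, we get
\begin{equation}\label{mono}
c_0-o(1)\le\rho(t,y)\le\rho(t,y_*)+o(1)\le1+o(1).
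\end{equation}

So (H4) is strict for small $\alpha$. By continuity, all the above estimates hold for every $T<T^*$ with $T\le R^2$.

\step5{Conclusion}

Suppose that $T^*>R^2$, and take $T=R^2$. By \eqref{en}, there is a time $t\le T$ at which $\sup_{y\ge1}|u|\le C\sqrt\alpha/R$. At this time, the last integral in \eqref{key} is $o(1)$. So \eqref{key} and \eqref{total} give $\rho(t,y_*)=c_0/2+o(1)$. This contradicts \eqref{mono} if $\alpha$ is small. Hence $T^*\le R^2$, and Remark \ref{end} applies.

We choose $\eta$ and then $\alpha$ so small that the sum of the norms in \eqref{norms} is at most $\varepsilon$. Finally we apply \eqref{scale} with $A=1$, choosing $l$ so that $gl^2$ is the given gravity constant. Since $g$ may be as small as we wish, $l$ may be as large as we wish. This scaling does not increase the norms in \eqref{norms}, and the new lifespan is at most $R^2/l^2\le\varepsilon$. \ef

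\subsection{Proof of Theorem \ref{dry}(b)}

For an integer $J\ge1$ and $b,\delta\in(0,1]$, let
\[
\rho_0=1-\frac1J\sum_{j=J+1}^{2J}\psi(2^jr)+b\,(\delta+r^k)^{1/\theta}\psi(2^{2J}r).
\]
This function is positive. By \eqref{atoms}, $\|\rho_0-1\|_{L^1\cap\dot B^2_{1,q}}\le\varepsilon$ for all $\delta$, provided that $J$ is large and then $b$ is small. We fix $J$ and $b$.

Next we apply \eqref{scale} with $A=b^{-1}l^{-s}$ and $l$ small, and we rename $\delta l^{-k}$ as $\delta$. For $\delta\le1$, the new initial height equals $(\delta+r^k)^{1/\theta}$ on $\{y\le2\}$, and this set lies in a disc independent of $l$ and $\delta$. There we have $0\le\zeta\le s$, and so $W=s(M/\rho)^\theta$ is bounded above and below. Hence the assumptions of Proposition \ref{core} on $\rho_0$ hold with a number $L$ independent of $l$ and $\delta$. Let $m=\frac12l^2\dv u_0(0)$, with the original $u_0$. For small $l$, the new velocity satisfies $|a-m|\le m/4$ for $t=0$, $y\le1$. The new gravity constant is $gbl^{2+s}$. So we can fix $l$ such that Proposition \ref{core} is applicable for $T\le1$, with $m_1=m/2$ and $m_2=2m$. Below, the constants are independent of $\delta$.

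Let $T<T^*$ and $T\le1$. We assume that on $[0,T]$,
\[
m_1\le a\le m_2\ \text{ at }y=1,\qquad \tfrac12\rho(0,y)\le\rho(t,y)\le2\rho(0,y)\ \text{ for }y\ge1 .
\]
By Proposition \ref{core}, $\rho^{\pm1}$ and $M^{\pm1}$ are bounded for $y\ge\frac12$. By Lemma \ref{ext}, $u$ is bounded for $y\ge1$, and $|a(t,1)-a(0,1)|\le Ct^\gamma$ for some $\gamma>0$. By \eqref{eqv} and \eqref{rhoy}, $\rho_y$ is bounded for $y\ge1$. For $0<h\le1$, the quantity
\[
\int_y^{y+h}\frac{2y'}\rho\,dy'=r(t,y+h)^2-r(t,y)^2
\]
differs from its initial value by at most $Cyt$. Therefore $|\rho(t,y)-\rho(0,y)|\le C(h+t/h)$, and we take $h=\sqrt t$. It follows that our assumptions are strict as long as $T\le T_1$, where $T_1\in(0,1]$ is independent of $\delta$. So they hold for all $T<T^*$ with $T\le T_1$.

At the origin, \eqref{c2} now gives
\[
\frac d{dt}\rho(t,0)^\sigma=-2\sigma a(t,0)\rho(t,0)^\sigma\le-ct .
\]
Since $\rho(t,0)>0$ and $\rho(0,0)=\delta^{1/\theta}$, we get $\min\{T^*,T_1\}\le C\delta^{\sigma/(2\theta)}$. For small $\delta$ this forces $T^*<T_1$, and $T^*\to0$ as $\delta\to0$. Remark \ref{end} completes the proof. \ef

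\section{The proof of global existence}

We prove Theorem \ref{global}. Suppose that $T^*<\infty$. We will verify the assumptions of Proposition \ref{local}(b). The constants below may depend on the data and on $T^*$, and all estimates are for $t<T^*$.

\step1{A weighted bound for the height}

By \eqref{energy}, $|y^2-r^2|\le Cr$. So $|y-r|\le C_0$ for some $C_0\ge1$. Fix a label $y_0>0$, and let $X(t)$ be the position of this particle. Let $\varphi(r)$ be a cutoff that equals $1$ for $r\le y_0+C_0$ and $0$ for $r\ge y_0+C_0+1$, with derivatives bounded independently of $y_0$. Put $f=r^{1-n}\varphi$ and $P=\frac g2(\rho^2-1)$, and define
\[
H(t)=-\int_{y_0}^\infty r^{-n}v\,\varphi\,y\,dy=X^{1-n}(\rho(t,X)-1)+\int_X^\infty\bigl((\rho-1)f'-\rho uf\bigr)dr .
\]
By \eqref{eqv},
\begin{equation}\label{rv}
D_t(r^{-n}v)=-nr^{-n-1}u^2-g\rho\,r^{-n}(v-u).
\end{equation}
After an integration by parts, this gives
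\[
H'=-X^{1-n}P(t,X)+\int_X^\infty\Bigl(-Pf'+n\rho u^2\frac fr-r^{1-n}\varphi'\rho u^2+\rho\,(r^{1-n}\varphi'u)_r\Bigr)dr .
\]

First let $y_0$ be large. All the integrals are then over an interval of bounded length on which $r\sim y_0$. By \eqref{energy}, the integral in $H$ is $O(y_0^{1/2-n})$, and the integral in $H'$ is $O(y_0^{1/2-n}(1+D(t)))$. When $|H|\ge Cy_0^{1/2-n}$, the functions $H$ and $P(t,X)$ have the same sign. Since $H(0)=0$, we conclude that $|H|\le Cy_0^{1/2-n}$. Hence $|\rho-1|\le Cy_0^{-1/2}$.

So there is $y_1$ such that $\rho^{\pm1}$ and $M^{\pm1}$ are bounded for $y\ge y_1/2$. By Lemma \ref{ext} and \eqref{eqv}, $u$ and $v$ are bounded for $y\ge y_1$. It remains to study the region $Q=\{y\le y_1\}$, where $r\le C$.

Now let $y_0\le y_1$. We have $f'=(1-n)r^{-n}\varphi+r^{1-n}\varphi'$ and $P\ge-g/2$, and $\varphi'$ is supported in $r\ge1$. So \eqref{energy} gives $H'\le C(1+D)$, and thus $H\le C$. On the other hand,
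\[
\int_X^\infty\rho|u|f\,dr\le C\Bigl(\int_X^\infty\rho r^{1-2n}\varphi\,dr\Bigr)^{1/2}\le(1-n)\int_X^\infty\rho r^{-n}\varphi\,dr+C .
\]
Therefore $H\ge X^{1-n}\rho(t,X)-C$, and we have proved that
\begin{equation}\label{rhoup}
\rho\le Cr^{n-1}\quad\text{in }Q .
\end{equation}

\step2{Bounds for $u$ and $w$}

We compare $a$ with $\pm Ke^{\Lambda t}r^{-j}$ in $Q$, where $0<j<2$. We take $K\ge1$ so large that there is no contact at $t=0$ or at $y=y_1$. There is none near the axis either, because $a$ is bounded on compact time intervals. At a first contact point, \eqref{eqa} and \eqref{Pf} give
\begin{equation}\label{touch}
\Lambda+(1-j)a+\frac{j(2-j)}{r^2}\le\Bigl(\kappa-j-\frac{g\rho}a\Bigr)\frac wr .
\end{equation}
The assumption of Theorem \ref{global} says that $r^{-n}v$ is bounded at $t=0$. We take $K$ larger than this bound.

Suppose that $n=0$. We take $j=1$ and consider both signs. Up to the first contact, $|u|\le Ke^{\Lambda t}$, and so $|v|\le Ke^{\Lambda t}$ by \eqref{rv}. Then \eqref{touch} and \eqref{rhoup} give $\Lambda+r^{-2}\le2g\rho\le C/r$. This is impossible for large $\Lambda$. Hence $u$ and $w$ are bounded, and so is $\rho$.

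Suppose that $n>0$. We make three comparisons.

(i) Take $j=1-n$, $\Lambda=0$ and the upper sign. Up to the first contact, $u\le Kr^n$, and so $v\le Kr^n$ by \eqref{rv}. Thus $w\le0$ at the contact point. By \eqref{rhoup}, we have $g\rho/a\le2n=\kappa-j$ there if $K$ is large. This contradicts \eqref{touch}. Hence $u,v\le Cr^n$.

(ii) Take $j=\kappa$ and the lower sign. At the contact point, $(1-j)a>0$ and $w\le Cr^n+r|a|\le Cr|a|$. So \eqref{touch} gives $\Lambda+(1-n^2)r^{-2}\le Cr^{n-1}$, which is impossible for large $\Lambda$. Hence $a\ge-Cr^{-\kappa}$ and $w/r\le Cr^{-\kappa}$.

(iii) Take $j=1-n$ and the lower sign. At the contact point, $g\rho/|a|\le C$. By (ii), \eqref{touch} gives $\Lambda+(1-n^2)r^{-2}\le Cr^{-\kappa}$. Since $\kappa<2$, this is impossible for large $\Lambda$.

In both cases, we have shown that
\begin{equation}\label{uw}
|u|\le Cr^n,\qquad w\le Cr^n\qquad\text{in }Q .
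\end{equation}
Integrating the second bound, we get $\rho(t,r)\le C\rho(t,r')$ for $r'<r$ in $Q$. Consequently $\rho\ge c$ and $\rho\le CM$ in $Q$.

\step3{Bounds for $a$ and $\rho$}

Let $j=n$ if $n>0$, and $j=\frac12$ if $n=0$. By \eqref{rhoup} and \eqref{uw}, or by the boundedness of $\rho$ if $n=0$, we have $\cP a\ge-Cr^{j-2}$ in $Q$. Let $f=(1+r^j)^{-1}$. Then $\chi=jr^j/(1+r^j)\in[0,j]$ and $\chi_r\ge0$. By \eqref{Pf} and \eqref{uw},
\[
\frac{\cP f}f\ge cr^{j-2}-Cr^{n-1},\qquad \frac{\cP r^{-j}}{r^{-j}}\ge cr^{-2}-Cr^{n-1}.
\]
Since $j-2<n-1$, for large $\Lambda$ the condition \eqref{axis} holds and $\cP(e^{\Lambda t}f)\ge cr^{j-2}$. The comparison principle gives $a\ge-Ke^{\Lambda t}f$ for large $K$. Since $D_tM=-2aM$, the function $M$ is bounded in $Q$, and hence so is $\rho$.

Finally, let $\bar a=Ke^{\Lambda t}f$. We have
\[
\frac{\cP(\bar a-a)}{\bar a}=\Lambda+(1-\chi)a+\frac{r\chi_r+\chi(2-\chi)}{r^2}-\Bigl(\kappa-\chi-\frac{g\rho}{\bar a}\Bigr)\frac wr .
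\]
For large $K$, the last bracket lies in $[0,2]$. By \eqref{uw}, the right-hand side is then at least $\Lambda+cr^{j-2}-Cr^{n-1}$, which is nonnegative for large $\Lambda$. Hence $a\le\bar a$.

Thus $\rho$, $\rho^{-1}$, $u$ and $a$ are bounded on $[0,T^*)\times\R^2$, in contradiction with Proposition \ref{local}(b). For the last assertion of the theorem, note that a radial function in $C^\kappa$ with $\kappa>1$ has zero gradient at the origin. \ef

\end{document}
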